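\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}\newcommand{\cA}{\mathcal A}\newcommand{\cE}{\mathcal E}\newcommand{\cM}{\mathcal M}\newcommand{\cX}{\mathcal X}
\newcommand{\g}{\mathfrak g}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\ob}{ob}\DeclareMathOperator{\Nm}{Nm}\DeclareMathOperator{\Hom}{Hom}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\title{N\'eron--Severi Lie algebra and autoequivalences of hyperk\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
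Let $Y$ be a projective hyperk\"ahler manifold with $b_2(Y)\geq 5$, of arbitrary deformation type. We prove the conjecture of Lunts that the Zariski closure of the image of $AutD^b(Y)$ in $GL(H(Y,\Q))$ has Lie algebra $\g_{NS}(Y)$. If the Picard number is at least $3$ this image is arithmetic, which gives Kontsevich's conjecture for mirror symmetric families of such manifolds.

The main step is to extend a fiberwise Fourier--Mukai transform over all the singular fibers of a very general Lagrangian fibration, with no assumption on these fibers.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The group $G^{eq}(Y)$ of a hyperk\"ahler manifold}
Two Lie algebras act on the rational cohomology of a smooth complex projective variety $Y$. The N\'eron--Severi Lie algebra $\g_{NS}(Y)$ is generated by the Lefschetz $sl_2$-triples of the ample classes \cite{LL}. The other one, $L^{eq}(Y)$, is the Lie algebra of the Zariski closure of the image $G^{eq}(Y)$ of $AutD^b(Y)$ in $GL(H(Y,\Q))$. For abelian varieties they coincide \cite{GLO}, and Lunts proposed the following.

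\begin{conj}[\cite{Lu}]\label{conj}
If $Y$ is a projective hyperk\"ahler manifold, then $L^{eq}(Y)=\g_{NS}(Y)$.
\end{conj}

In \cite{Lu} this is checked for K3 surfaces and, using \cite{Ta}, for their Hilbert squares. The inclusion $\subset$ is also proved there on the submodule generated by $1$. The difficulty lies in the opposite inclusion. Line bundles account for the degree $2$ part of $\g_{NS}(Y)$, but for the rest one needs autoequivalences which move the class of a point.

\begin{thm}\label{main}
Conjecture \ref{conj} holds whenever $b_2(Y)\geq5$. If moreover the Picard number of $Y$ is at least $3$, then $G^{eq}(Y)$ is commensurable with an arithmetic subgroup of the algebraic group with Lie algebra $\g_{NS}(Y)$.
\end{thm}

All known hyperk\"ahler manifolds have $b_2\geq7$. We do not treat the hypothetical case $b_2\leq4$, and we do not prove arithmeticity for Picard number $1$ or $2$. The proof uses the hyperk\"ahler SYZ theorem, which was known for the known deformation types and is proved in general in the recent preprints \cite{EM}, \cite{OA}: a nonzero nef isotropic line bundle has a power which defines a Lagrangian fibration.

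\subsection{Kontsevich's conjecture for mirror symmetric families}
In the form given in \cite{Lu}, this conjecture compares the monodromy group of a family with the group $G^{eq}$ of a very general member of the mirror family. It is proved there for K3 surfaces and abelian varieties. Let $\Lambda$ be the lattice $H^2$ of a hyperk\"ahler manifold. We call two hyperbolic sublattices $M,M^\vee\subset\Lambda$ mirror symmetric if $\Lambda_\Q$ is the orthogonal sum of $M_\Q$, $M^\vee_\Q$ and a hyperbolic plane. By the monodromy group of the $M^\vee$-polarized family we mean the group of monodromy operators of $\Lambda$ which fix $M^\vee$ pointwise.

\begin{cor}\label{kon}
Assume that $\rk M\geq3$ and let $Y$ be a very general $M$-polarized manifold. Then $G^{eq}(Y)$ and the monodromy group of the $M^\vee$-polarized family are isomorphic up to finite groups.
\end{cor}

\subsection{Two constructions of derived equivalences}
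Theorem \ref{main} rests on the next two results. The term ``very general'' is made precise in \ref{statement}.

\begin{thm}\label{relative}
Let $\pi:X\to B$ be a very general Lagrangian fibration of a projective hyperk\"ahler manifold with $b_2\geq5$ and Picard number $2$. Let $L$ be a $\pi$-ample isotropic line bundle, and let $N>0$ be sufficiently divisible. Then there is a sheaf $K$ on $X\times_BX$, flat over both factors, which is the kernel of an autoequivalence of $D^b(X)$. On a smooth fiber this autoequivalence is the convolution with a simple semi-homogeneous bundle $F$ with $c_1(F)/\rk F=L/N$ and $\chi(F)=1$.
\end{thm}

\begin{thm}\label{bundle}
Let $Y$ be a projective hyperk\"ahler manifold with $b_2\geq5$. Then there exist a projective deformation $Y'$ of $Y$, a Brauer class $\alpha$ on $Y'$, and a twisted vector bundle on $Y'\times Y$ which induces an equivalence $D^b(Y',\alpha)\simeq D^b(Y)$.
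\end{thm}

Let us recall the earlier work. Relative Fourier--Mukai transforms were constructed by Arinkin \cite{Ar} for compactified Jacobians of integral planar curves, and by Yu for intermediate Jacobian fibrations with integral fibers (see \cite{HS}). In Theorem \ref{relative} the fibers may be reducible or nonreduced and the polarization type is arbitrary. Twisted equivalences given by vector bundles are known for the types K3$^{[n]}$ \cite{Ma2}, \cite{KK}, generalized Kummer \cite{DWZ} and OG10 \cite{HS}. Each of these constructions starts from an explicit model. We are not aware of one for OG6 or for a manifold of unspecified type.

We borrow several ideas. Composing the transforms along two transverse fibrations is due to Kapustka--Kapustka \cite{KK} and Hartlieb--Shah \cite{HS}. Moving the resulting kernel along twistor lines is the method of Verbitsky, Buskin and Markman \cite{Ma2}. The support estimate in Lemma \ref{support} follows Arinkin and Ng\^o, and is used as in \cite{BKR}. Obtaining vector bundles from a quantization in characteristic $p$ goes back to Bezrukavnikov and Kaledin \cite{BK}; see also \cite{BKTV}. We need a multiplicative version, modelled on quantum tori at a root of unity as in the work of Fock--Goncharov and Kontsevich, and we construct it from scratch.

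Here is the idea behind Theorem \ref{relative}. The kernel $K$ is defined in codimension one by stable reduction and then extended as an $S_2$ sheaf. It is flat as soon as the reflexive sheaves $V_j$, the transforms of $L^j$, are locally free for infinitely many $j$. The rank of $V_j$ is $p^n$, where $\dim X=2n$ and $p=1+Nj$. When $p$ is prime we identify $\mathcal End(V_j)$, locally over $B$, with a deformation to characteristic $0$ of the Frobenius direct image of the structure sheaf. The latter is locally free regardless of what the fibers look like.

\subsection{Organization of the paper}
Section 2 contains generalities, including the inclusion $L^{eq}\subset\g_{NS}$. The Azumaya algebras are constructed in Section 3, and Theorem \ref{relative} is proved in Section 4. In Section 5 we deduce Theorems \ref{bundle} and \ref{main}.

\section{Some generalities}

\subsection{Notation}
Hyperk\"ahler manifolds have dimension $2n$. Since the case of K3 surfaces is known, we take $n\geq2$. We write $\sigma$ for the symplectic form and $q$ for the Beauville--Bogomolov form. Line bundles and their first Chern classes are denoted by the same letters. The Mukai vector is $v(E)=ch(E)\sqrt{td}$. If $\rk E>0$ we put $\kappa(E)=ch(E)\exp(-c_1(E)/\rk E)$, with components $\kappa_i\in H^{2i}$. This class is also defined for a projective bundle $S$. If $S$ has rank $r$, then $\ob(S)\in H^2(-,\Z/r)$ denotes the obstruction to lifting it to $SL_r$.

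\subsection{The total Lie algebra}\label{LLV}
Let $\tilde H=\Q e\oplus H^2(X,\Q)\oplus\Q\eta$ be the orthogonal sum of $H^2$ and a hyperbolic plane, with $\tilde q(e,\eta)=-1$. Put $\widetilde{NS}=\Q e\oplus NS_\Q\oplus\Q\eta$. The Lie algebra $\g$ generated by all Lefschetz triples is $\mathfrak{so}(\tilde H)$, and $\g_{NS}=\mathfrak{so}(\widetilde{NS})$ \cite{LL}. Both preserve the Mukai pairing. They are graded in degrees $-2,0,2$ by the operator $h$, which acts on $H^i$ by $i-2n$.

The lines spanned by the classes $\exp\lambda$, $\lambda\in H^2(X,\C)$, are dense in a closed orbit in $\PP(H(X,\C))$. This orbit is the quadric of isotropic lines in $\tilde H_\C$; the classes $1$ and $[pt]$ correspond to $e$ and $\eta$. By \cite[Thm.~A,~B]{Ta}, the action $\Phi^H$ of an autoequivalence $\Phi$ normalizes $\g$ and preserves the submodule generated by $1$. Hence it preserves the quadric. It therefore induces a Hodge similitude $\bar\Phi$ of $\tilde H$, unique up to a scalar, with $\Ad\Phi^H=\Ad\bar\Phi$ on $\g$. In particular $\bar\Phi$ preserves $\widetilde{NS}$.

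The sheaf $\cO_X$ is atomic \cite{Ma1}, \cite{Be}. That is, there is a rational number $r_X>0$ such that $\sqrt{td}$ is annihilated by the stabilizer in $\g$ of $w=e+r_X\eta$.

\begin{lemma}\label{RR}
There is a polynomial $\mathsf R$ of degree $n$ such that $\langle g\sqrt{td},g'\sqrt{td}\rangle=\mathsf R(\tilde q(gw,g'w))$ for all $g,g'\in Spin(\tilde H_\C)$.
\end{lemma}

\begin{proof}
We may take $g=1$. The left side is then a regular function of $g'w$ on an affine quadric, and is invariant under the stabilizer of $w$. So it is a polynomial in $\tilde q(w,g'w)$. Riemann--Roch for line bundles gives its degree.
\end{proof}

\begin{prop}\label{upper}
Let $Y$ be a projective hyperk\"ahler manifold, and let $\mathbf G\subset GL(H(Y,\Q))$ be the connected algebraic group with Lie algebra $\g_{NS}(Y)$. Then a subgroup of finite index in $G^{eq}(Y)$ is contained in an arithmetic subgroup of $\mathbf G$.
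\end{prop}

\begin{proof}
The group $G^{eq}(Y)$ preserves the Mukai pairing and the image of topological $K$-theory. It commutes with the Hodge group of $H(Y,\Q)$ and normalizes $\g_{NS}$. Let $\mathbf C$ be the $\Q$-group of Mukai isometries which commute with $\g_{NS}$ and with the Hodge group. It preserves the grading, the Hodge decomposition and the Lefschetz decomposition, so $\mathbf C(\mathbb R)$ is compact by the Hodge--Riemann relations. A subgroup of finite index in $G^{eq}(Y)$ acts on $\g_{NS}$ by inner automorphisms, hence lies in an arithmetic subgroup of the almost direct product $\mathbf G\cdot\mathbf C$. It remains to note that arithmetic subgroups of $\mathbf C$ are finite.
\end{proof}

\subsection{Lagrangian fibrations}\label{fibr}
Let $\pi:X\to B$ be a Lagrangian fibration with $X$ projective of Picard number $2$. The base $B$ is normal; we do not need it to be smooth. Let $\ell=\pi^*\cO_B(1)$, where $\cO_B(1)$ is very ample and $H^1(X,\ell)=0$. Fix a $\pi$-ample line bundle $L$ with $q(L)=0$. Denote by $B^{sm}\subset B_{reg}$ the locus over which $\pi$ is smooth, and by $A$ a smooth fiber. For a holomorphic function $f$ on an open set $U\subset B$, let $v_f$ be its Hamiltonian vector field on $X_U=\pi^{-1}(U)$. We will use the following facts.

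\begin{itemize}
\item[(L1)] All components of all fibers are Lagrangian. The sheaves $R^i\pi_*\cO_X$ are torsion free. Over $B_{reg}$ they are locally free, and $df\mapsto v_f\lrcorner\, c_1(L)$ is an isomorphism $\Omega^1\simeq R^1\pi_*\cO_X$ (Koll\'ar, Matsushita; see \cite{Mat}, \cite[Prop.~3.6]{Ou}).
\item[(L2)] The pullback of a prime divisor of $B$ is a prime divisor. Indeed, its components have classes in $\Q\ell$, so there is only one by Zariski's lemma. It has multiplicity $1$ by \cite[Thm.~1.1]{Kim}.
\item[(L3)] The hyperplane $\ell^\perp\subset H^2(X,\Q)$ restricts to zero on every fiber. Indeed, it is spanned by $\ell$ and the smallest Hodge substructure containing $\sigma$. These vanish on a resolution of the fiber, hence on the fiber \cite[8.2.7]{De}.
\end{itemize}

Let $t_f$ be the time one flow of $v_f$, and put $\xi_f=t_f^*L\otimes L^{-1}$. The flows act trivially on $R^1\pi_*\cO_X$, so $\xi_f=\exp(v_f\lrcorner\, c_1(L))$ is additive in $f$. Let $\nu(b)$ be the minimal rank of $d\pi$ on $X_b$. By Sard's theorem,
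\begin{equation}\label{sard}
\dim\{b\mid\nu(b)\leq k\}\leq k .
\end{equation}
The slope of an $n$-dimensional sheaf $G$ on a fiber is defined by $\chi(G\otimes L^k)=c\,(k+\mu(G))^n+O(k^{n-2})$. Stability means slope stability unless stated otherwise. A sheaf on a reduced fiber has \emph{constant rank} if its generic rank is the same on all components.

\begin{lemma}\label{fiber}
Let $Z=(X_b)_{red}$.

(1) If all $\xi_f$ become trivial on a resolution of a subvariety $Z'\subset Z$, then $\dim Z'\leq n-\nu(b)$.

Assume further that $b\in B_{reg}$, that $X_b$ is reduced and that $\nu(b)\geq n-1$. Let $p>0$ and $j$ be integers, and let $G$ be an $n$-dimensional sheaf on $Z$ with $t_{pf}^*G\simeq G\otimes\xi_f^j$ for all $f$.

(2) The polynomial $\chi(G\otimes L^k)$ is divisible by $(k+j/p)^{n-1}$.

(3) If $j=0$ and $\mu(G)>0$, then $H^0(G\otimes\xi)\neq0$ for infinitely many $\xi\in\Pic^0(Z)$.
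\end{lemma}

\begin{proof}
Let $P\subset Aut(Z)$ be the Zariski closure of the group of flows. It is connected and commutative; let $a$ be the dimension of its abelian quotient. The maximal affine subgroup fixes some point $z$. The orbit of $z$ has dimension at most $a$ and is tangent to all $v_f(z)$. Hence $a\geq\nu(b)$.

For $g\in P$ put $\xi_g=g^*L\otimes L^{-1}$. The hypotheses define constructible subgroups of $P$, so they hold for all $g$. The hypotheses and the negations of the conclusions are preserved by a general specialization to some $\overline{\mathbb F}_l$, so we may work over this field. There every extension of an abelian variety by a commutative affine group splits up to isogeny. Thus $P$ contains an abelian variety $A'$ of dimension $a$, which acts with finite stabilizers.

Sending $z$ to the pullback of $L$ by its orbit map defines a morphism $\varphi$ from $Z$ to an ample component of $\Pic(A')$. We identify this component with $\hat A'$. The map $\varphi$ is equivariant for an isogeny $A'\to\hat A'$, so its fibers are isomorphic and have dimension $n-a$. The bundles $\xi_g$, $g\in A'$, are the pullbacks of the elements of $\Pic^0(\hat A')$. In the situation of (1) the map $\varphi$ is therefore constant on $Z'$, which proves (1).

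Put $s=j/p$. Choose $c>0$ and a line bundle $\Theta$ on $\hat A'$ such that $L'=L^c\otimes\varphi^*\Theta^{-1}$ is $A'$-invariant. The sheaves $R^i\varphi_*(G\otimes L'^k)$ are semi-homogeneous bundles with $c_1/\rk=s\Theta/c$. Their Chern characters are multiples of $\exp(s\Theta/c)$ \cite{Mu}. If $\Gamma$ is a fiber of $\varphi$, we get
$$\chi(Z,G\otimes L^k)=\mathrm{const}\cdot(k+s)^a\,\chi(\Gamma,G\otimes L^k).$$
This gives (2). In the situation of (3) it forces $a=n-1$ and $\chi(\Gamma,G)>0$. Then for every $g'\in P$ the bundle $\varphi_*(G\otimes\xi_{g'})$ is nonzero and homogeneous, so $H^0(G\otimes\xi_{g'}\otimes\xi_g)\neq0$ for some $g\in A'$. By (L1) the $\xi_{g'}$ fill an $n$-dimensional group, whereas $\dim A'=n-1$. This proves (3).
\end{proof}

We also recall some facts about bundles on $A$. Let $p$ be a prime not dividing $\chi(L|_A)$.

\begin{itemize}
\item[(A1)] A semistable bundle with $\kappa_2=0$ is an iterated extension of stable projectively flat bundles with the same $c_1/\rk$ \cite[Thm.~2]{Si}. These are simple and semi-homogeneous.
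\item[(A2)] A simple semi-homogeneous bundle $V$ with $c_1/\rk=jL/p^m$, $p\nmid j$, has rank $p^{mn}$. Any other one with the same $c_1/\rk$ is $V\otimes\xi$ with $\xi\in\hat A$, and $V\otimes\xi\simeq V$ exactly when $\xi\in\hat A[p^m]$ \cite{Mu}.
\end{itemize}

\section{Azumaya algebras from characteristic $p$}

\subsection{Statement}\label{statement}
We keep the notation of \ref{fibr} and assume $b_2\geq5$. Embed $X$ in a product of two projective spaces by means of a very ample line bundle and $\ell$. We call $\pi$ \emph{very general} if, for suitable coordinates, the Hilbert point of $X$ lies over the generic point of a component of the Hilbert scheme over $\Q$. All deformations preserving $NS(X)$ are embedded, so this excludes only countably many proper analytic subsets from the space of such deformations. From now on $\pi$ is very general.

Fix a general linear curve section $C\subset B$ defined by rational equations. Then $C\subset B_{reg}$, the variety $\pi^{-1}(C)$ is smooth, and the fibers over $C$ are reduced by (L2). Fix also a finite cover of $B$ by small Stein open sets $U$. We choose them so that $X_U$ retracts to a fiber and the local invariant cycle theorem \cite[6.2.9]{BBD} holds for $U$.

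Let $p$ be a large prime and $r=p^n$. By (L3) the image of $H^2(X,\Z/r)$ in $H^2(X_U,\Z/r)$ is generated by $L$. So a projective bundle of rank $r$ on $X$ lifts on each $X_U$ to a vector bundle whose determinant is a power of $L$, and it makes sense to ask if it is semistable on a fiber. Put $v_p=p^{-h/2}\sqrt{td}$; thus the component of $\sqrt{td}$ in $H^{2i}$ is multiplied by $p^{n-i}$.

\begin{thm}\label{azumaya}
For every large prime $p$ and every integer $j$ there are projective bundles $S,S'$ of rank $r$ on $X$ with $\kappa(S)\kappa(S')\,td=v_p^2$, each of which has the following properties.

(1) Its restriction to $A$ has $\ob=p^{n-1}jL$ and $\kappa_2=0$.

(2) Its restriction to $X_b$, $b\in C$, is semistable, and every subsheaf of the same slope has constant rank.
\end{thm}

The proof occupies the rest of this section.

\subsection{Ordinary reduction}
Spread out $X,\pi,L,\sigma,C$ over an integral scheme $T$ which is smooth over $\Z$ and \'etale over the Hilbert scheme. We shrink $T$ so that the finitely many geometric and cohomological properties of $X$ used below hold for all fibers. Let $k$ be an algebraic closure of the function field of a component of $T\otimes\mathbb F_p$, and let $X_k$ be the corresponding fiber.

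The Cartier operator does not kill $\sigma$. Indeed, the kernel of the surjection $H^2_{dR}\to H^0(\mathcal H^2_{dR})\neq0$ is horizontal for the Gauss--Manin connection and contains $L$ and $\ell$. If it contained $\sigma$, it would contain the first and second derivatives of $\sigma$. But by the local Torelli theorem these classes together span $H^2_{dR}$ in characteristic $0$, hence also for large $p$.

Let $Fr:Z\to X_k$ be the relative Frobenius of the variety $Z$ whose Frobenius twist is $X_k$. Write $\cO=\cO_Z$, so that $\cO^p=\cO_{X_k}$. We scale $\sigma$ on $Z$ so that it is fixed by the Cartier operator. Then so is $\sigma^n$, and by Serre duality Frobenius is bijective on $H^{2n}(\cO)$. The ring $H^\bullet(\cO)$ is generated by $H^2(\cO)$, so Frobenius is bijective on all of it. Therefore
\begin{equation}\label{vanish}
H^i(Z,\cO/\cO^p)=0\quad\text{for all }i .
\end{equation}

A \emph{chart} on an affine scheme \'etale over $Z$ is a collection of units $x_1,\dots,x_{2n}$ with $\sigma=\omega_x:=\sum_{i\leq n}d\log x_i\wedge d\log x_{n+i}$. In a chart $\{x_i,x_j\}=\epsilon_{ij}x_ix_j$, where $(\epsilon_{ij})$ is the standard symplectic matrix.

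\begin{lemma}
The variety $Z$ is covered by charts.
\end{lemma}

\begin{proof}
At a closed point choose coordinates $x_i\equiv1$ such that $\delta=\sigma-\omega_x$ vanishes there. Grade forms by their weight in the variables $x_i-1$, and let $\gamma$ be the lowest part of $\delta$; it has weight $m\geq3$. The Cartier operator fixes $\delta$ and divides weights by $p$, so it kills $\gamma$. Thus $\gamma$ is exact. We can then cancel it by multiplying the $x_i$ by units congruent to $1$ modulo $\mathfrak m^{m-1}$. Iteration gives a formal chart. In a basis of $\cO$ over $\cO^p$ the equation $\omega_x=\sigma$ is polynomial with coefficients in $\cO^p$, so Artin approximation applies.
\end{proof}

\subsection{Local quantizations}
Let $\zeta$ be a primitive $p$-th root of unity and $R=W(k)[\zeta]$. The element $\hbar=\zeta^{1/2}-\zeta^{-1/2}$, where $\zeta^{1/2}=\zeta^{(p+1)/2}$, is a uniformizer, and $p$ has valuation $p-1$. Consider the quantum torus over $R$ with invertible generators $x_i$ and relations $x_ix_j=\zeta^{\epsilon_{ij}}x_jx_i$. Its center is $R[x_i^{\pm p}]$, and it becomes Azumaya when $p$ is inverted.

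Given a chart $x$, let $\cO'$ be the $\hbar$-adically complete formally \'etale $R[x_i^{\pm p}]$-algebra which lifts $\cO^p$. Let $\cA_x$ be the base change of the quantum torus to $\cO'$. We normalize its monomials so that $x^mx^{m'}=\zeta^{\epsilon(m,m')/2}x^{m+m'}$. This identifies $\cA_x/\hbar^2$ with $\cO[\hbar]/\hbar^2$, equipped with the product
$$f*g=fg+\tfrac{\hbar}{2}\{f,g\},$$
and $\hbar^{-1}[\ ,\ ]$ reduces modulo $\hbar^2$ to the Poisson bracket. \emph{Isomorphisms between such algebras are always required to be the identity modulo $\hbar^2$.}

The trace of the regular representation of $\cA_x$ over $\cO'$ is $p^{2n}\tau$, where $\tau$ is the constant term in the monomial basis. Conjugation by $x_i$ is $1+\hbar\partial_i$ modulo $\hbar^2$, where $\partial_i=x_i^{-1}\{x_i,-\}$. The operators $\partial_i$ are diagonal in the monomial basis. Hence their Koszul complex on $\cO$ is exact except for the constant terms.

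\begin{lemma}\label{local}
(1) For two charts $x,y$ on the same affine scheme, $\cA_x\simeq\cA_y$.

(2) Every automorphism of $\cA_x$ has the form $\Ad(u)\circ s_v$. Here $u\in1+\hbar\cA_x$ and $s_v(x_i)=v_ix_i$ with $v_i\in1+\hbar^2\cO'$.

(3) The automorphisms of $\cO'$ obtained in this way are exactly those congruent to the identity modulo $\hbar^{p+1}$. An automorphism of $\cA_x$ which is trivial on $\cO'$ has the form $\Ad(u)$.
\end{lemma}

\begin{proof}
(1) Lift $y_i\in\cO\subset\cA_x/\hbar^2$ to $\tilde y_i\in\cA_x$, and write $\tilde y_i\tilde y_j=\zeta^{\epsilon_{ij}}u_{ij}\tilde y_j\tilde y_i$. Then $u_{ij}=1+\hbar^{m+1}b_{ij}$ with $m=2$. We show how to increase $m$. In this paragraph $\partial_i$ refers to the chart $y$. Reordering $\tilde y_i\tilde y_j\tilde y_l$ in two ways gives
$$\partial_ib_{jl}-\partial_jb_{il}+\partial_lb_{ij}\equiv0\pmod\hbar .$$
The element $u_{ij}$ has determinant $1$ in the regular representation. So $\tau(\log u_{ij})=0$, and $\tau(b_{ij})\equiv0$ modulo $\hbar$. The reduction of $\tau$ is $\cO^p$-linear, kills Poisson brackets and sends $1$ to $1$, so it is also the constant term for the chart $y$. Hence $b_{ij}\equiv\partial_ja_i-\partial_ia_j$ for some $a_i$. Replacing $\tilde y_i$ by $(1+\hbar^ma_i)\tilde y_i$ increases $m$.

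In the limit the $\tilde y_i$ satisfy the relations of the quantum torus. They generate $\cA_x$ over $\cO'$ by Nakayama's lemma, so the $\tilde y_i^p$ are central. This gives the isomorphism.

(2) Suppose that $g(x_i)=(1+\hbar^ma_i)x_i$ with $m\geq2$. The relations give $\partial_ia_j\equiv\partial_ja_i$. So $a_i\equiv c_i-\partial_if$ with $c_i\in\cO'$. Then $g$ agrees with $\Ad(1+\hbar^{m-1}f)\circ s_{1+\hbar^mc}$ modulo $\hbar^{m+1}$, and we iterate.

(3) The automorphism $s_v$ multiplies $x_i^p$ by $v_i^p$, and the $p$-th power map is a bijection from $1+\hbar^2\cO'$ to $1+\hbar^{p+1}\cO'$.
\end{proof}

By the lemma the centers, taken modulo $\hbar^{p+1}$, glue to a flat lifting $X_*$ of $X_k$ over $R/\hbar^{p+1}$.

\begin{lemma}\label{norm}
Every line bundle on $X_k$ lifts to $X_*$.
\end{lemma}

\begin{proof}
Let $f\in\cA_x^\times$ have reduction $f_0\in\cO$. Then $f^p\equiv f_0^p$ modulo $\hbar^2$, so $f^p=zu$ with $z$ central and $u\in1+\hbar^2\cA_x$. Put $\Nm(f)=z\exp\tau(\log u)$. Since $1+\hbar^2\cO'$ is torsion free, this is the unique element of $\cO'$ which is congruent to $f_0^p$ modulo $\hbar^2$ and has $p^{2n}$-th power $\det(f)^p$. Hence $\Nm$ is multiplicative and compatible with isomorphisms. It maps $1+\hbar^2\cA_x$ into $1+\hbar^{p+1}\cO'$.

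Via $\cO\subset\cA_x/\hbar^2$ we obtain a map of sheaves $\cO^\times\to\cO_{X_*}^\times$ which lifts $f\mapsto f^p$. It is multiplicative, because $f*g*f=f^2g$ and units are \'etale locally squares. Apply it to transition functions.
\end{proof}

\subsection{Gluing}
By Lemma \ref{norm} and the vanishing of $H^1$ of the two line bundles, the projective embedding of $X_k$ lifts to $X_*$. So $X_*$ comes from an $R/\hbar^{p+1}$-point of $T$. This extends to an $R$-point because $T$ is smooth. Let $\cX$ be the corresponding family. The generic point of $\operatorname{Spec}R$ goes to the generic point of $T$, and an algebraic closure of its residue field is isomorphic to $\C$ over the function field of $T$. Since $\pi$ is very general, we may thus identify the geometric generic fiber of $\cX$ with $X$, together with $\pi$, $L$ and $C$.

Choose a finite cover of $Z$ by charts, indexed by $a$. Identify the center of each local algebra with the completion of $\cO_\cX$, extending the identification with $\cO_{X_*}$. By Lemma \ref{local} there are isomorphisms $g_{ab}$ on the overlaps which respect these identifications, and $g_{ab}g_{bc}g_{ca}=\Ad(u_{abc})$. If $u_{abc}\equiv1$ modulo $\hbar^m$, its leading term is a \v Cech $2$-cocycle with values in $\cO/\cO^p$. By \eqref{vanish} we can remove it by changing the $g_{ab}$. In the limit, and by Grothendieck's existence theorem, we get a locally free $\cO_\cX$-algebra $\cA$. Its special fiber is $Fr_*\cO$ and its generic fiber is Azumaya.

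Let $\lambda\in\Z$, and let $f_{ab}$ be transition functions of $L^\lambda$ on $Z$. The obstruction to lifting them to a cocycle in $(\cA/\hbar^2)^\times$ is the class of $\frac12\{\log f_{ab},\log f_{bc}\}$ in $H^2(\cO)$. This is a multiple of $\sigma^{-1}\lrcorner\,c_1(L)^2$, which vanishes because $q(L)=0$. Using \eqref{vanish} again, we find lifts $\tilde f_{ab}\in\cA^\times$ such that
$$\tilde f_{ab}\tilde f_{bc}\tilde f_{ca}\in1+\hbar^2\cO_\cX .$$
Regluing $\cA$ by $\Ad\tilde f_{ab}$ gives an algebra $\cA_\lambda$, again with special fiber $Fr_*\cO$; we take $\cA_0=\cA$. Regluing by left multiplication gives a twisted bimodule $\cM_\lambda$ which lifts $Fr_*L^\lambda$. The algebra $\mathcal End_{\cO_\cX}(\cM_\lambda)$ is Azumaya on all of $\cX$, and its generic fiber is that of $\cA_\lambda\otimes\cA_0^{op}$. Let $S_\lambda$ be the projective bundle on $X$ defined by $\cA_\lambda$.

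\subsection{Proof of Theorem \ref{azumaya}}
Riemann--Roch for Frobenius gives $ch(Fr_*L^\lambda)\,td=\exp(\lambda L/p)\,v_p^2$. By specialization,
\begin{equation}\label{kappa}
\kappa(S_\lambda)\,\kappa(S_0)^\vee\,td=v_p^2 .
\end{equation}
In particular $\kappa(S_\lambda)$ does not depend on $\lambda$. Since $T_X|_A$ has trivial Chern classes, $\kappa_2(S_\lambda)|_A=0$.

Let us check (2) for $S_\lambda$ and its dual. A subsheaf of either one on $X_b$ gives a one-sided ideal $I\subset\cA_\lambda|_{X_b}$. We must show that $\mu(I)\leq0$, and that $I$ has constant rank in case of equality. After a finite extension of $R$, the point $b$ specializes to a point $b_0$, and $I$ specializes to an ideal $I_0$ in the structure sheaf of $Fr^{-1}(X_{k,b_0})$. We have $\chi(I\otimes L^k)=\chi(I_0\otimes L^{pk})$. This structure sheaf has a filtration whose $p^n$ factors are isomorphic to $\cO_{Z_0}$, where $Z_0$ is a fiber of $Z$ over the curve $C$.

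So it suffices to show that $\cO_{Z_0}$ is stable of slope $0$. The fiber $Z_0$ is a reduced connected divisor in the smooth variety $\pi^{-1}(C)$, whose canonical class is trivial near $Z_0$. Let $D\subsetneq Z_0$ be a union of components. By Riemann--Roch, the slope of the subsheaf $\cO_D(D-Z_0)\subset\cO_{Z_0}$ has the sign of $D^2L^{n-1}$. This number is negative by Zariski's lemma, and (2) follows.

Next write $\ob(S_\lambda)|_A=u_\lambda L$ with $u_\lambda\in\Z/r$. By (2), (A1) and (A2) we have $u_0/r\in\frac1p\Z$. Choose a fiber of $\cX$ which is smooth over $R$. The restriction of $H^2(\cX,\cO_\cX)$ to it is zero, since the fiber is Lagrangian. Taking logarithms, we see that the twisting cocycle of $\cM_\lambda$ is trivial on this fiber. There $\cM_\lambda$ is an ordinary vector bundle lifting $Fr_*L^\lambda$, so it has $c_1/\rk=\lambda L/p$. Hence $u_\lambda/r-u_0/r\equiv\lambda/p$ modulo $\Z$. We can therefore choose $\lambda,\lambda'$ such that $S=S_\lambda$ and $S'=S_{\lambda'}^\vee$ satisfy (1). By \eqref{kappa} this completes the proof. \qed

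\section{Fourier--Mukai transform along a Lagrangian fibration}

In this section we prove Theorem \ref{relative}. The proof takes several steps.

\subsection{The kernel}
Over $B^{sm}$ the variety $X$ is a torsor under an abelian scheme $P$, and $L$ defines a polarization $\phi_L:P\to\hat P$. Choose $N$ such that $\frac N2\phi_L^{-1}$ is a homomorphism. Restricting the Poincar\'e bundle to its graph gives a relatively ample line bundle $\hat L$ on $\hat P$. Let $F$ be the vector bundle on $P$ which is the Fourier transform of $\hat L^{-1}$. On a fiber, $F$ is simple and semi-homogeneous, with $c_1/\rk=L/N$ and $\chi(F\otimes L^k)=(1+Nk)^n$. Convolution with $F$ is an equivalence. Over $B^{sm}$ we define $K$ as the pullback of $F$ by the map $(x,y)\mapsto y-x$.

Regard $K$ as a family of sheaves $K_x$ on the second factor. By Langton's theorem \cite[2.B]{HL} it extends to a flat family of Gieseker semistable sheaves over the generic point of each divisor of the first factor. These sheaves are Gieseker stable, because their Hilbert polynomial has constant term $1$. So we get a flat family of Gieseker stable sheaves over an open set $X^\dagger\subset\pi^{-1}(B_{reg})$ whose complement in $X$ has codimension $\geq2$.

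Let $K$ be its direct image on $X\times_BX$. It is a coherent $S_2$ sheaf whose support is irreducible of dimension $3n$. The two projections are equidimensional, so the sheaves
$$V_j=p_{1*}(K\otimes p_2^*L^j),\qquad W_j=p_{2*}(K\otimes p_1^*L^j)$$
are reflexive. Let $\Phi$ be the transform from the first factor to the second, and $\Phi^t$ the transform in the other direction. For large $j$ we have $W_j=\Phi(L^j)$ and $V_j=\Phi^t(L^j)$, and the formation of these sheaves commutes with restriction to every point. Only finitely many Hilbert polynomials occur among the $K_x$. Hence:
\begin{equation}\label{flat}
\text{for $j\gg0$, $K$ is flat over the first factor exactly where $V_j$ is locally free.}
\end{equation}
The same holds for $W_j$ and the second factor.

\begin{lemma}\label{homog}
For a function $f$ on a Stein open set $U\subset B$ there are isomorphisms
$$(t_f\times t_f)^*K\simeq K,\qquad (1\times t_{Nf})^*K\otimes p_1^*\xi_f\otimes p_2^*\xi_f^{-1}\simeq K .$$
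\end{lemma}

\begin{proof}
Both hold on smooth fibers. Replace $f$ by $\tau f$ with a parameter $\tau\in\C$, and let $K'$ be the left side. Then $\cM=p_{1*}\mathcal Hom(K,K')$ is a reflexive sheaf of rank $1$, that is a line bundle, on $X_U\times\C$. At a general point of any divisor the evaluation map $\cM\otimes K\to K'$ is a nonzero map between Gieseker stable sheaves with the same Hilbert polynomial. So it is an isomorphism in codimension one, and hence everywhere.

The bundle $\cM$ is trivial for $\tau=0$ and on all smooth fibers. Write $\cM=\exp\gamma$, where $\gamma\in H^1(\cO)$ vanishes for $\tau=0$. On a smooth fiber $\gamma$ is integral for all $\tau$, hence zero. By (L1), $\gamma=0$.
\end{proof}

\begin{lemma}\label{support}
Let $B'\subset B$ be an open set over which $K$ is flat over the first factor. Then over $B'$ the kernel $Q$ of $\Phi^R\Phi$, where $\Phi^R$ is the right adjoint, is a Cohen--Macaulay sheaf of pure dimension $2n$.
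\end{lemma}

\begin{proof}
The fiber of $Q$ at $(x,x')$ is $R\Hom(K_{x'},K_x)[2n]$. So $Q$ has Tor-amplitude in $[-2n,0]$. By the acyclicity lemma (see \cite[\S5]{BKR}) it suffices to show that its support has dimension $\leq2n$.

By Lemma \ref{homog}, twisting the family $K$ by $p_1^*\xi_f$ amounts to applying an autoequivalence of $X_U$ to all its members. Hence $Q\otimes(\xi_f\boxtimes\xi_f^{-1})\simeq Q$. Fix $x\in X_b$, and let $Z'$ be a component of the support of $Q|_{\{x\}\times X}$. On a resolution of $Z'$ some cohomology sheaf of the pullback of $Q$ has positive rank $m$. Taking determinants, we see that $\xi_f^m=\xi_{mf}$ is trivial there for all $f$. Lemma \ref{fiber}(1) gives
\begin{equation}\label{dim}
\dim Z'\leq n-\nu(b),
\end{equation}
and we conclude by \eqref{sard}.
\end{proof}

\subsection{Codimension one}

\begin{prop}\label{codim1}
There is an open set $B^\circ\subset B_{reg}$, with complement of codimension $\geq2$, over which the fibers are reduced, $\nu\geq n-1$, the sheaf $K$ is flat over both factors, and $\Phi$ is an equivalence.
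\end{prop}

\begin{proof}
The first two conditions follow from (L2) and \eqref{sard}. A reflexive sheaf is locally free in codimension $2$. So by \eqref{flat} the nonflat locus in either factor has codimension $\geq3$. By Lemma \ref{homog} it is invariant under the flows, whose orbits now have dimension $\geq n-1$. Hence it does not dominate a divisor of $B$.

Over $B^{sm}$ the sheaf $Q$ is a line bundle on the diagonal. Suppose that another component $\Gamma$ of its support dominates a divisor $D$. By \eqref{dim}, its symmetric version and (L2), both projections map $\Gamma$ onto $\pi^{-1}(D)$, with one-dimensional fibers. At a general point $(x,x')\in\Gamma$ the sheaves $K_x,K_{x'}$ are Gieseker stable and $\Hom(K_x,K_{x'})\neq0$. So $K_{x'}$ is constant as $x'$ moves along a curve through a smooth point of the fiber $X_b$.

Near such a point $X_b$ is an orbit of the flows, and $K_{t_{Nf}x'}\simeq K_{x'}\otimes\xi_f^{-1}$ by Lemma \ref{homog}. Moreover $K_{x'}$ is a perfect complex on $X_b$, since $X\times_BX$ is smooth along $\{x'\}\times X_b$. Taking determinants, we find that $\xi_f^{\rk F}|_{X_b}$ is trivial along a curve of covectors $df(b)$. This contradicts (L1).

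So after shrinking $B^\circ$ the Cohen--Macaulay sheaf $Q$ is a line bundle on the diagonal. The unit $\cO_\Delta\to Q$ is nonzero at each point, so $\Phi$ is fully faithful. The canonical bundle is trivial, so the left and right adjoints of $\Phi$ agree. As the derived category is indecomposable, $\Phi$ is an equivalence.
\end{proof}

We choose the curve $C$ of \ref{statement} inside $B^\circ$. From now on $j$ is large, $p=1+Nj$, $s=j/p$, and $V$ denotes $V_j$ or $W_j$. We give the arguments for $V_j$; those for $W_j$ are the same. Lemma \ref{homog} gives
\begin{equation}\label{Vhom}
V\otimes\xi_f\simeq\Phi^t(L^j\otimes\xi_f^p),\qquad t_{pf}^*V\simeq V\otimes\xi_f^j .
\end{equation}
On a smooth fiber $V$ is simple and semi-homogeneous of rank $r=p^n$, with $c_1/r=sL$. Hence $c_1(V)/r\in sL+\Q\ell$.

\begin{lemma}\label{semistable}
For $b\in B^\circ$ the bundle $V_b=V|_{X_b}$ is simple and semistable.
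\end{lemma}

\begin{proof}
By (L1) every $\xi\in\Pic^0(X_b)$ is the restriction of some $\xi_f$. The equivalence $\Phi^t$ is linear over $B^\circ$, so \eqref{Vhom} gives $\Hom(V_b,V_b\otimes\xi)=H^0(X_b,\xi^p)$. The fiber is reduced and connected. Therefore $V_b$ is simple, and this space vanishes for all but finitely many $\xi$.

Suppose that $V_b$ is unstable, with maximal destabilizing subsheaf $V'$. Then $V'$ satisfies the second relation in \eqref{Vhom}. So $V'\otimes V_b^\vee\subset\mathcal End(V_b)$ is invariant under the flows and has positive slope. This contradicts Lemma \ref{fiber}(3).
\end{proof}

\subsection{Comparison with the Azumaya algebras}

\begin{prop}\label{free}
If $j$ is large and $p=1+Nj$ is prime, then $V$ is locally free and $v(V)=\exp(c_1(V)/r)\,v_p$.
\end{prop}

\begin{proof}
Let $S$ be one of the two bundles of Theorem \ref{azumaya}. We show that on each $X_U$ it is isomorphic to $\PP(V)$.

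\emph{Step 1: smooth fibers.} The set $B'\subset B^\circ$ over which $S$ is semistable is open and contains $C$. So its complement has codimension $\geq2$. By (L3) and Theorem \ref{azumaya}(1) we have $\ob(S)=c_1(V)$ in $H^2(X_U,\Z/r)$. Thus $S$ lifts to a vector bundle $S_U$ with $\det S_U\simeq\det V$.

Let $b\in U\cap B'\cap B^{sm}$. By (A1) and (A2), $S_U|_{X_b}\simeq V_b\otimes\xi$, where $\xi^r$ is trivial and $\xi$ is unique modulo $\hat X_b[p]$. The set of such $\xi$ is closed in the covering space $\hat P[r]$ and has constant cardinality over the base. So we get an element of $H^1(A,\Z/p^{n-1})$ which is invariant under the monodromy of $U\cap B^{sm}$. Since $p$ is large, it lifts to an invariant integral class. Again because $p$ is large, the local invariant cycle theorem shows that it comes from $H^1(X_U,\Z)$. After twisting $S_U$ by a torsion line bundle, we may therefore assume that $S_U|_{X_b}\simeq V_b$ for all such $b$.

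The sheaf $\mathcal N=\pi_*\mathcal Hom(V,S_U)$ is then reflexive of rank $1$. It is invertible on $U\cap B_{reg}$, and a local generator is an isomorphism on the smooth fibers over $B'$.

\emph{Step 2: the bundle $V_b$ is stable for $b\in C$.} Restrict a generator of $\mathcal N$ to $C$ and divide by a power of a local coordinate. We get a nonzero map $V_b\to S_U|_{X_b}$ between semistable sheaves of slope $s$. By Theorem \ref{azumaya}(2), its image has a stable quotient of slope $s$ and constant rank.

Let $V'\subset V_b$ be the intersection of the kernels of all surjections onto such stable sheaves. The quotient $V_b/V'$ has slope $s$ and constant rank, and is polystable outside codimension $2$. So $V'$ has constant rank $r'<p^n$, and has slope $s$ if it is nonzero. Being canonical, $V'$ satisfies the second relation in \eqref{Vhom}. Lemma \ref{fiber}(2) now gives
$$\chi(V'\otimes L^k)=r'\chi(L|_A)\,(k+j/p)^n .$$
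This is an integer for $k=0$, and $p$ does not divide $j\chi(L|_A)$. Hence $r'=0$. So $V_b$ is polystable outside codimension $2$. It is simple and satisfies $S_2$, so it is stable.

\emph{Step 3: extension.} Stability is an open condition, so after shrinking $B'$ in codimension $2$ the bundle $V$ is stable on all fibers over $B'$. By (L2) a local generator of $\mathcal N$ is nonzero on the general fiber over any divisor. There it maps a stable sheaf to a semistable one with the same Hilbert polynomial, so it is an isomorphism. Thus $V\otimes(\pi^*\mathcal N)^{\vee\vee}\to S_U$ is an isomorphism in codimension one, and hence everywhere. Here $(\pi^*\mathcal N)^{\vee\vee}$ is a line bundle because $X$ is smooth. So $V$ is locally free and $\PP(V)\simeq S$ on $X_U$.

\emph{Step 4: characteristic classes.} Thus $S$ is obtained from $\PP(V)$ by regluing over a finite cover of $B$. Over a connected open subset of $B$ the automorphism group of $\PP(V)$ is finite, since it embeds in $\hat A[p]$. Shrink the cover slightly. Over a small neighborhood of each point of $B$, average a connection on $\PP(V)$ over this finite group. Then patch these connections using a partition of unity pulled back from $B$. The result is invariant under the regluing, so it gives a connection on $S$ with the same Chern--Weil forms. Hence $\kappa(V)=\kappa(S)$.

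This applies to both bundles of Theorem \ref{azumaya}. So $\kappa(V)^2\,td=v_p^2$, as required.
\end{proof}

\subsection{End of the proof of Theorem \ref{relative}}
By Dirichlet's theorem, Proposition \ref{free} applies to an infinite set $J$ of integers $j$. By \eqref{flat} the sheaf $K$ is flat over both factors, and by Lemma \ref{support} the kernel $Q$ is a sheaf. The unit $\cO_\Delta\to Q$ is an isomorphism over $B^\circ$, hence injective. Let $Q'$ be its cokernel. For $i\neq j$ in $J$ we have
\begin{equation}\label{euler}
\chi\bigl(Q'\otimes(L^j\ell^m\boxtimes L^{-i})\bigr)=\chi(W_i,W_j\otimes\ell^m)-\chi(L^i,L^j\ell^m).
\end{equation}
The left side has degree $\leq n-2$ in $m$, because $Q'$ is supported over $B\setminus B^\circ$.

Write $p_j=1+Nj$ and $c_j=c_1(W_j)/p_j^n$. By Proposition \ref{free}, $v(W_j\otimes\ell^m)=g\sqrt{td}$ with $g=\exp(c_j+m\ell)\,p_j^{-h/2}$. By Lemma \ref{RR}, the first term on the right of \eqref{euler} is the value of $\mathsf R$ at
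$$-\tfrac12p_ip_j\,q(c_j-c_i+m\ell)+\mathrm{const}=-(j-i)\,q(L,\ell)\,m+\mathrm{const}.$$
Here we used $p_ip_j(j/p_j-i/p_i)=j-i$. The second term is the value of $\mathsf R$ at a linear function of $m$ with the same leading coefficient. Since $\mathsf R$ has degree $n$ and the difference has degree $\leq n-2$, the constants agree as well.

So \eqref{euler} vanishes identically, and the Hilbert polynomial of $Q'$ is zero. Thus $Q'=0$ and $\Phi$ is fully faithful. As $K_X$ is trivial, $\Phi$ is an equivalence. \qed

\section{Conjecture \ref{conj} for hyperk\"ahler manifolds with $b_2\geq5$}

Let $Y$ be a projective hyperk\"ahler manifold with $b_2\geq5$. Put $\Lambda=H^2(Y,\Z)$ and fix an ample class $\theta\in\Lambda$.

\subsection{A deformation with two fibrations}

\begin{lemma}\label{two}
The component of the marked moduli space containing $Y$ contains a projective manifold $X$ with two very general Lagrangian fibrations $\pi_i:X\to B_i$, whose classes $\ell_1,\ell_2$ span $NS(X)_\Q$, and such that $\theta\in NS(X)$.
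\end{lemma}

\begin{proof}
By \cite{AV} there is a constant $c$, depending only on the deformation type, with the following property. If $NS(X)$ has no class $x$ with $-c\leq q(x)<0$, then the K\"ahler cone of $X$ is the positive cone.

Put $d=q(\theta)$. A rational isotropic line outside $\theta^\perp$ is spanned by $k\theta+u$, with $u\in\theta^\perp\cap\Lambda$ primitive and $k>0$. Then $q(u)=-dk^2$, so $dk\in\Z$. An integral vector in the plane $\Pi=\langle\theta,u\rangle$ has the form $(a\theta+bu)/d$ with $a,b\in\Z$. Its square is $(da-dkb)(da+dkb)/d^3$. If this is negative, it is at most $-k/d^2$.

We claim that $k$ can be made large. Choose a prime $l$ such that $\theta^\perp$ is isotropic over $\Q_l$. The form $q$ is isotropic over $\Q$ because $b_2\geq5$. By weak approximation there are rational isotropic lines outside $\theta^\perp$ which are $l$-adically arbitrarily close to $\theta^\perp$. For these, $dk$ is divisible by a high power of $l$.

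Now take $X$ very general with $NS(X)_\Q=\Pi$. The two boundary rays of its ample cone are rational, isotropic and nef. They define Lagrangian fibrations by the SYZ theorem \cite{EM}, \cite{OA}.
\end{proof}

The class $\ell_1+\ell_2$ is ample, so $(\pi_1,\pi_2)$ is finite. We apply Theorem \ref{relative} to $\pi_1$ with $L=\ell_2$ and $N=N_1$, and to $\pi_2$ with $L=\ell_1$ and $N=N_2$. We choose the $N_i$ sufficiently divisible and such that $N_1\ell_1+N_2\ell_2\in\Q\theta$. Let $K_i$ be the kernels and $\Phi_i$ the autoequivalences. Let $\cE$ be the kernel of $\Phi=\Phi_2\Phi_1$.

The sheaves $K_1,K_2$ are flat over the middle factor of $X^3$, so their tensor product is a sheaf. Its fiber over a point $y$ of that factor is $K_1^y\boxtimes K_2^y$, where $K_i^y$ denotes the restriction of $K_i$. This fiber is Cohen--Macaulay for generic $y$ and pure for $y$ of codimension one. So the tensor product satisfies $S_2$. Its support is finite over $X\times X$, and therefore $\cE$ is a reflexive sheaf of positive rank. Write $c_1(\cE)/\rk\cE=p_1^*\beta+p_2^*\beta'$.

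\begin{lemma}\label{Bfield}
After composing $\Phi_2$ with a line bundle we have $\beta'=\ell_1/N_2+\ell_2/N_1$. In particular $\beta'\in\Q\theta$.
\end{lemma}

\begin{proof}
The quadric of $\widetilde{NS}$ is $\PP^1\times\PP^1$, where the point $(a,b)$ corresponds to $\exp(a\ell_1+b\ell_2)$. The point $(\infty,b)$ is the class of a semi-homogeneous bundle with $c_1/\rk=b\ell_2$ on a fiber of $\pi_1$, and $(\infty,\infty)$ is the class of a point. Since $\Phi_1$ commutes with $\otimes\,\ell_1$ and its action on smooth fibers is known, it acts by
$$(a,b)\mapsto\bigl(a+u_1,\ b/(1+N_1b)\bigr)$$
for some $u_1\in\Q$. Similarly $\Phi_2$ acts by $(a,b)\mapsto(a/(1+N_2a),\,b+u_2)$. So $\Phi$ sends $(\infty,\infty)$ to $(1/N_2,\,1/N_1+u_2)$. It remains to show that $u_2\ell_2$ is integral.

Put $m=q(\ell_1,\ell_2)$, and identify $e,\ell_1,\ell_2,m\eta$ with the standard basis of $\Q^2\otimes\Q^2$. Applying the formula for $\Phi_2$ to $w$, we find that $\bar\Phi_2w$ is proportional to a vector of the form
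$$e+\lambda+t\eta,\qquad\lambda=(u_2+N_2r_X/m)\,\ell_2,\quad t\in\Q .$$
The stabilizer of this vector annihilates $v(\Phi_2\cO_X)$. So $\exp(-\lambda)\,v(\Phi_2\cO_X)$ is invariant under $\mathfrak{so}(H^2)$ and has no component in $H^2$. The object $\Phi_2\cO_X$ has rank $\chi(F)=1$, hence $\lambda=c_1(\Phi_2\cO_X)$. Since $N_2$ is sufficiently divisible, $u_2\ell_2$ is integral.
\end{proof}

\subsection{The kernel is a hyperholomorphic vector bundle}
Let $\phi$ be the operator on $H(X,\Q)$ defined by $\kappa(\cE)\sqrt{td_{X\times X}}$. Thus $\Phi^H=\exp(\beta')\,\phi\,\exp(\beta)$, and $\phi$ normalizes $\g$. We argue as in \cite[\S4]{Ma2}. The classes $\phi^{\pm1}[pt]$ lie on the quadric, and have nonzero component in $H^0$ and zero component in $H^2$. So they lie in $H^0$. Hence $\phi h\phi^{-1}=-h$, and $\phi$ maps $H^i$ to $H^{4n-i}$. It follows that
\begin{equation}\label{c2}
\kappa_2(\cE)=\psi-\tfrac{\rk\cE}{24}\bigl(p_1^*c_2(X)+p_2^*c_2(X)\bigr),\qquad\psi\in H^2\otimes H^2 .
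\end{equation}
Using $q$, view $\psi$ as an endomorphism of $H^2(X,\Q)$. It is invertible and normalizes $\mathfrak{so}(H^2)$, since $\phi$ does. So it is a Hodge similitude. Let $\psi_+$ be the one of $\pm\psi$ which preserves the positive cone. If $\omega$ and $\psi_+\omega$ are K\"ahler, they define a hyperk\"ahler structure on $X\times X$ for which $\psi$ is $SU(2)$-invariant. Then so is $\kappa_2(\cE)$, by \eqref{c2}.

\begin{lemma}\label{stable}
For small $\varepsilon>0$ and $\omega=\ell_1+\varepsilon\ell_2$, the sheaf $\cE$ is stable with respect to $p_1^*\omega+p_2^*\psi_+\omega$.
\end{lemma}

\begin{proof}
Let $A_i$ be a general fiber of $\pi_i$. Then
$$\cE|_{A_1\times A_2}=\bigoplus_{y\in A_1\cap A_2}K_1^y\boxtimes K_2^y .$$
The summands are stable, semi-homogeneous, numerically equivalent and pairwise nonisomorphic. In particular $\kappa_2(\cE)$ vanishes on $A_1\times A_2$. By (L3) this means $q(\psi\ell_1,\ell_2)=0$. So $\psi_+$ exchanges the rays of $\ell_1$ and $\ell_2$.

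The polarization is therefore $H_0+\varepsilon H_1$. Here $H_0$ is pulled back from an ample class on $B_1\times B_2$, and $H_1$ is nef and relatively ample. Both classes have vanishing $(2n+1)$-st power. Since $X$ is irreducible, the monodromy permutes the summands above transitively. So $\cE$ is stable on the generic fiber over $B_1\times B_2$.

For a subsheaf $\cE'$ of intermediate rank put $\delta=c_1(\cE')/\rk\cE'-c_1(\cE)/\rk\cE$. The difference of slopes is a positive multiple of
$$\delta H_0^{2n}H_1^{2n-1}+\varepsilon\,\delta H_0^{2n-1}H_1^{2n}.$$
Uniformly in $\cE'$, the first term is bounded above by a negative constant and the coefficient of $\varepsilon$ is bounded above. The lemma follows.
\end{proof}

We use Verbitsky's theorem \cite[Thm.~3.19, Claim 3.16]{V2}, see also \cite[\S6]{Ma3}. It says that a polystable reflexive sheaf with $SU(2)$-invariant $c_1$ and $c_2$ has a hyperholomorphic connection, and that its singular set is trianalytic. We apply it to $\mathcal End(\cE)$, which has the same singular set $\Sigma$ as $\cE$.

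\begin{lemma}\label{locfree}
The sheaf $\cE$ is locally free.
\end{lemma}

\begin{proof}
Let $\Sigma_i\subset X\times_{B_i}X$ be the locus where $K_i$ is not Cohen--Macaulay. It lies over the complement of $B_i^{sm}$. By flatness over both factors, its fibers over either factor have dimension $\leq n-1$. By flatness over the middle factor, $(x,z)\in\Sigma$ if and only if there is $y$ with $\pi_1y=\pi_1x$ and $\pi_2y=\pi_2z$ such that $(x,y)\in\Sigma_1$ or $(y,z)\in\Sigma_2$.

Suppose that $(x,y)\in\Sigma_1$. The set $\Sigma_x=\{z\mid(x,z)\in\Sigma\}$ is trianalytic. By the above it does not dominate $B_2$, but it contains the fiber of $\pi_2$ through $y$. Take a minimal trianalytic subvariety of $\Sigma_x$ containing a component of this fiber. Its singular locus is trianalytic, so the component meets its smooth locus. This smooth locus is symplectic of dimension $<2n$, and cannot contain an isotropic subvariety of dimension $n$. Hence $\Sigma_1=\emptyset$, and by symmetry $\Sigma_2=\emptyset$.
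\end{proof}

\subsection{Proof of Theorem \ref{bundle}}
We follow \cite[\S5]{Ma2} and \cite[Thm.~2.3]{KK}. Take $\varepsilon$ irrational in Lemma \ref{stable}. Then the twistor lines of $\omega$ and $\psi_+\omega$ contain manifolds with trivial Picard group. The projective bundle $\PP(\cE)$ extends over the twistor family of $X\times X$ and is stable on its fibers.

At a point where both Picard groups are trivial, stability does not depend on the K\"ahler class, and the K\"ahler cones are the positive cones. So we may choose any K\"ahler class on the second factor and its preimage under $\psi_+$ on the first. By \eqref{c2} and Verbitsky's theorem, the projective bundle extends over the new twistor family. Any two marked manifolds with trivial Picard group in the same component are joined by a chain of twistor lines meeting at such manifolds \cite[\S5.4]{Ma2}. A generic twistor line through $Y$ contains one of them.

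We arrive at a projective bundle on $Y'\times Y$, for some deformation $Y'$, with the same topological type as $\PP(\cE)$. The manifold $Y'$ is projective, since $\psi^{-1}\theta$ is a rational $(1,1)$-class of positive square. The bundle is twisted by the Brauer classes given by $\beta$ and $\beta'$. The class on $Y$ is trivial by Lemma \ref{Bfield}.

For two points $x,x'$ of the first factor, the bundle $\cE_x^\vee\otimes\cE_{x'}$ is untwisted and hyperholomorphic along each of these lines. The dimensions of its cohomology groups are constant along a twistor line \cite[Cor.~8.1]{V1}. So it remains acyclic for $x\neq x'$, and it has $h^0=1$ for $x=x'$. By the Bondal--Orlov criterion for twisted sheaves \cite[Thm.~3.2.1]{Ca} we get an equivalence $\Psi:D^b(Y',\alpha)\to D^b(Y)$. \qed

\subsection{Proof of Theorem \ref{main} and Corollary \ref{kon}}
The inclusion $L^{eq}(Y)\subset\g_{NS}(Y)$ follows from Proposition \ref{upper}. Tensor products with line bundles show that $L^{eq}(Y)$ contains $\g_{NS}(Y)_2$.

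For a line bundle $M$ on $Y'$, the functor $\Psi\circ(M\otimes-)\circ\Psi^{-1}$ is an autoequivalence of the untwisted category $D^b(Y)$. By Riemann--Roch it acts on cohomology as
$$\exp(\beta')\,\phi\,\exp(c_1(M))\,\phi^{-1}\exp(-\beta').$$
The operator $\phi:H(Y')\to H(Y)$ is defined by Hodge classes, normalizes $\g$ and reverses the grading. So it conjugates $\g_{NS}(Y')_2$ onto $\g_{NS}(Y)_{-2}$. Moreover $\exp(\beta')$ lies in the Zariski closure of $G^{eq}(Y)$, because $\beta'\in NS(Y)_\Q$. Hence $L^{eq}(Y)$ contains $\g_{NS}(Y)_{-2}$. These two pieces generate $\g_{NS}(Y)$, which proves Conjecture \ref{conj} for $Y$.

Let the Picard number $\rho$ be at least $3$. Then $\mathbf G(\mathbb R)$ is locally isomorphic to $SO(2,\rho)$, so it is almost simple of real rank $2$. The group $G^{eq}(Y)\cap\mathbf G$ is discrete and Zariski dense. It contains the lattice $\exp NS(Y)$ in a nontrivial horospherical subgroup. By the theorem of Raghunathan, Venkataramana, Oh and Benoist--Miquel \cite[Thm.~1.1]{BM}, such a group is a lattice. By Proposition \ref{upper} it is commensurable with an arithmetic subgroup of $\mathbf G$.

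Finally, in the situation of Corollary \ref{kon} we have $NS(Y)_\Q=M_\Q$. So $\widetilde{NS}$ is isometric to $(M^\vee)^\perp_\Q$. By Theorem \ref{main}, $G^{eq}(Y)$ is, up to finite groups, an arithmetic subgroup of the orthogonal group of this space. So is the monodromy group of the $M^\vee$-polarized family, since monodromy operators form a subgroup of finite index in $O(\Lambda)$ \cite{V3}. \qed

\end{document}
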